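\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dpp}{\,\frac{dp}{(2\pi)^d}}
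\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[On isolated vortices of the BdG equations]{On isolated vortices of the Bogoliubov--de Gennes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Bogoliubov--de Gennes equations of BCS theory, coupled with Amp\`ere's law, in dimensions two and three. For every nonzero winding number and every temperature slightly below the critical one, we construct an exact isolated vortex. It bifurcates from the normal state and, after rescaling, is close to the Ginzburg--Landau vortex. Its magnetic field decays exponentially and has quantized flux. For winding number one we also prove that its core carries the bound states predicted by Caroli, de Gennes and Matricon. Vortices of neutral superfluids are obtained as well.
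\end{abstract}

\maketitle

\section{Introduction and main results}

The Bogoliubov--de Gennes (BdG) equations are the stationary equations of the microscopic theory of superconductivity of Bardeen, Cooper and Schrieffer \cite{BCS}. In this paper we show that, near the critical temperature, they possess the basic nonuniform solution expected by the theory: a single vortex in an infinite sample, together with the magnetic field generated by its own current. We then describe this solution at infinity and find its low-lying quasiparticle levels.

We first introduce the equations and review what is known about them.

\subsection{Basics on the BdG equations}

Let $d\in\{2,3\}$ and $\mu\in\R$. We write $p=-i\nabla$, $\xi(p)=|p|^2-\mu$ and $\hat\varphi(p)=\int\varphi(r)e^{-ip\cdot r}dr$. The Laplacian is denoted by $\nabla^2$, the polar angle of $\R^2$ by $\theta$, and spaces of bounded continuous functions by $C_b$. For $x,y\in\R^d$ we set
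\[
 X=\tfrac12(x_\perp+y_\perp)\in\R^2,\qquad r=x-y\in\R^d,\qquad\text{where }x_\perp=(x_1,x_2).
\]
If $d=3$, all objects are invariant under translations in $x_3$, so that a vortex is a straight line, and $\R^2$ is identified with $\R^2\times\{0\}$.

\begin{defi}[Configurations]
Let $E$ be the space of those $\varphi\in C_b(\R^d,\C)$ that are even in $r_\perp$ and, if $d=3$, in $r_3$. A \emph{configuration} is a pair $u=(A,\alpha)$ with $A\in C_b(\R^2,\R^2)$, $\dive A\in C_b(\R^2)$ and $\alpha\in C_b(\R^2,E)$. We regard $\alpha(X,r)$ as a symmetric kernel $\alpha(x,y)$ and set
\[
 |u(X)|:=|A(X)|+|\dive A(X)|+\sup_r|\alpha(X,r)|,\qquad\|u\|:=\sup_X|u(X)|.
\]
\end{defi}

Here $A$ is the magnetic potential and $\alpha$ is the Cooper pair wave function. Let $-V$ be the interaction potential. The \emph{quasiparticle Hamiltonian} is the self-adjoint operator
\[
 H(u):=\begin{pmatrix}h_A&\Delta\\ \Delta^*&-h_{-A}\end{pmatrix},\qquad h_A:=(p-A)^2-\mu,\qquad\Delta(x,y):=-2V(x-y)\alpha(x,y),
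\]
with domain $H^2(\R^d,\C^2)$. Given $T>0$, let $\nu_T(\lambda)=(1+e^{\lambda/T})^{-1}$. We denote by $\cA_T(u)$ the kernel of the upper right entry of $\nu_T(H(u))$, by $\gamma$ the upper left entry, and by
\[
 \cJ_T(u):=2\re\big[(p-A)\gamma\big](x,x)
\]
the current. For small $u$ these kernels are continuous (see Proposition \ref{prop:series}). If $d=3$, the third component of the current vanishes by parity.

\begin{defi}[BdG equations]
Let $g\geq0$. A configuration $u$ solves the \emph{BdG equations} at temperature $T$ if
\begin{equation}\label{eq:bdg}
 \alpha=\cA_T(u),\qquad-\nabla^2A=g\,\cJ_T(u),\qquad\dive A=0.
\end{equation}
In the \emph{neutral} case $g=0$ we require $A=0$.
\end{defi}

The constant $g$ is proportional to the squared charge of the particles. As usual in BCS theory, direct and exchange terms are omitted. Let $K_T:=\xi(p)/\tanh(\xi(p)/2T)$. Throughout the paper we make the following assumption.
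\begin{itemize}
\item[\textbf{(H)}] $V$ is real and radial, and $|V(r)|\leq Ce^{-c|r|}$ for some $C,c>0$. There is $T_c>0$ such that $K_{T_c}-V$ is nonnegative on $L^2(\R^d)$ and has a one-dimensional kernel.
\end{itemize}
The kernel is then spanned by a real radial function $\alpha_*\in H^2(\R^d)$. We set $t:=V\alpha_*=K_{T_c}\alpha_*$ and normalize $\alpha_*$ by $\langle t,\alpha_*\rangle=1$, where $\langle t,\varphi\rangle=\int t\varphi\,dr$.

\begin{remark}\label{rem:H}
The spectral condition in (H) is the usual one \cite{FHSS}, and $T_c$ is the critical temperature \cite{HHSS}. The condition holds if $\mu>0$ and $\hat V>0$, for instance for a Gaussian. Indeed, $K_T-V$ is positive for large $T$, while it has a negative eigenvalue for small $T$ because $1/|\xi|$ is not locally integrable. The Perron--Frobenius argument in momentum space gives simplicity, and also shows that $\hat t$ has no zeros.
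\end{remark}

\subsection{Background and known results}

Superconducting vortices were discovered by Abrikosov \cite{A} in the Ginzburg--Landau (GL) theory, which Gor'kov \cite{G} derived formally from BCS theory for $T$ close to $T_c$. In our setting the GL equations for $\psi:\R^2\to\C$ and $a:\R^2\to\R^2$, with $\dive a=0$, read
\begin{equation}\label{eq:gl}
 \Lambda_0(p-2a)^2\psi=\Lambda_1\psi-\Lambda_2|\psi|^2\psi,\qquad-\nabla^2a=\frac\sigma2\re\big(\bar\psi\,(p-2a)\psi\big).
\end{equation}
To define the coefficients, introduce for $q\in\R^2$ the Fourier multiplier in the variable $r$
\begin{equation}\label{eq:L}
 L_T(q):=\frac{\tanh(\xi_+/2T)+\tanh(\xi_-/2T)}{\xi_++\xi_-},\qquad\xi_\pm:=\xi(p\pm q/2).
\end{equation}
It is positive and even in $q$, and $L_T(0)=K_T^{-1}$. Then
\begin{gather*}
 \ell(q):=\langle t,L_{T_c}(q)t\rangle=1-\Lambda_0|q|^2+O(|q|^4),\qquad
 \Lambda_1:=\frac1{2T_c}\int\frac{\hat t^{\,2}}{\cosh^2(\xi/2T_c)}\dpp,\\
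 \Lambda_2:=8T_c\sum_{\omega\in\pi T_c(2\Z+1)}\int\frac{\hat t^{\,4}}{(\omega^2+\xi^2)^2}\dpp,\qquad
 \sigma:=\frac{8g\Lambda_0}{1+g\chi},\qquad\chi:=-\frac13\int\nu_{T_c}'(\xi)\dpp.
\end{gather*}
Clearly $\Lambda_1,\Lambda_2,\chi>0$, and $\Lambda_0>0$ by Lemma \ref{lem:pair} below. The constant $\chi$ accounts for Landau diamagnetism.

Let $n\in\Z\setminus\{0\}$ and $s=|X|$. The GL vortex of winding number $n$ is a solution of the form
\begin{equation}\label{eq:vortex}
 \psi_0=f(s)e^{in\theta},\qquad a_0=\tfrac n2\,b(s)\nabla\theta,
\end{equation}
for which \eqref{eq:gl} becomes
\begin{equation}\label{eq:radial}
 \Lambda_0\Big(-f''-\frac{f'}s+\frac{n^2(1-b)^2}{s^2}f\Big)=\Lambda_1f-\Lambda_2f^3,\qquad-b''+\frac{b'}s=\sigma f^2(1-b).
\end{equation}
We use the following classical facts, where $f_\infty:=(\Lambda_1/\Lambda_2)^{1/2}$.
\begin{itemize}
\item If $\sigma>0$, there is a solution \eqref{eq:vortex}, smooth on $\R^2$, with $0<f<f_\infty$, $0<b<1$ and $f',b'>0$ on $(0,\infty)$, and with $(f,b)\to(f_\infty,1)$ as $s\to\infty$ (Plohr \cite{P}, Berger and Chen \cite{BC}; see the summary in \cite{GS}).
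\item If $\sigma=0$, there is a smooth solution with $b=0$ and with the same properties of $f$ (see \cite{CEQ,HH}).
\end{itemize}
We fix such a solution $U_0=(\psi_0,a_0)$ once and for all.

At the microscopic level, vortices were first studied by Caroli, de Gennes and Matricon \cite{CGM}. They took the existence of a vortex for granted and predicted that $H(u)$ has a ladder of bound states far below the energy gap, a phenomenon which GL theory cannot describe. The self-consistent problem has been treated by approximate and numerical methods, for instance in \cite{BKJT,GySc}.

The rigorous derivation of GL theory is due to Frank, Hainzl, Seiringer and Solovej \cite{FHSS}. Fields with nonzero flux were treated by Frank, Hainzl and Langmann \cite{FHL} for the linearized problem, and by Deuchert, Hainzl and Maier \cite{DHM1,DHM2} for the nonlinear one. These works concern the critical temperature, the minimal free energy and approximate minimizers, in a \emph{prescribed} field. Chenn and Sigal \cite{CS} studied the BdG equations with Amp\`ere's law and obtained vortex lattices by minimization over a periodicity cell. Most recently, Frank, Hainzl and Ou Yang \cite{FHO} considered critical points near $T_c$ without magnetic field. They proved that solutions of the BdG equation yield approximate solutions of the GL equation, and that solutions of the GL equation yield approximate solutions of the BdG equation.

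To the best of our knowledge, no exact isolated vortex of \eqref{eq:bdg} has been constructed so far, even for $g=0$.

\subsection{Main results}

Let $R_\varphi$ be the rotation by the angle $\varphi$ in the plane $(x_1,x_2)$ and let $S$ be the reflection $x_2\mapsto-x_2$. A configuration is called \emph{$n$-symmetric} if $A$ is a radial multiple of $\nabla\theta$ (so that $\dive A=0$) and
\begin{equation}\label{eq:sym}
 \alpha(R_\varphi x,R_\varphi y)=e^{in\varphi}\alpha(x,y),\qquad\alpha(Sx,Sy)=\overline{\alpha(x,y)}.
\end{equation}

\begin{thm}[Existence of vortices]\label{thm:ex}
Assume \textup{(H)} and let $g\geq0$ and $n\in\Z\setminus\{0\}$. There exist $\ep_0,C>0$ such that, for every $\ep\in(0,\ep_0)$ and $T=T_c(1-\ep^2)$, the following holds.
\begin{itemize}
\item[(i)] The equations \eqref{eq:bdg} have an $n$-symmetric solution
\begin{equation}\label{eq:sol}
 A(X)=\ep\,a_\ep(\ep X),\qquad\alpha(X,r)=\ep\,\psi_\ep(\ep X)\,\alpha_*(r)+\ep^{5/2}\rho_\ep(\ep X,r),
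\end{equation}
where $(\psi_\ep,a_\ep)$ has the form \eqref{eq:vortex} with real profiles $f_\ep,b_\ep$, and
\[
 \|(\psi_\ep,a_\ep)-(\psi_0,a_0)\|_{C_b^{1,3/4}}\leq C\ep^{1/2},\qquad\|\rho_\ep\|_\infty\leq C\ep^{1/4}.
\]
\item[(ii)] They also have a translation invariant solution $(0,\alpha_T(r))$, with $\alpha_T$ real and radial and $\|\alpha_T-\ep f_\infty\alpha_*\|_\infty\leq C\ep^{3/2}$.
\end{itemize}
\end{thm}

No smallness is required of $g$, $V$ or $n$. The second result says that the vortex is isolated: far from the core it approaches, locally, a gauge transform of the homogeneous state $\alpha_T$.

\begin{thm}[Screening and flux quantization]\label{thm:decay}
Let $\ep$ be small enough. There exist $C,c>0$, depending on $\ep$, such that the solutions of Theorem \ref{thm:ex} satisfy $|\alpha(X,r)|+|\alpha_T(r)|\leq Ce^{-c|r|}$ and, for $|X|\geq1$ and $|r|\leq|X|/2$,
\[
 \big|\alpha(x,y)-e^{in(\theta(x_\perp)+\theta(y_\perp))/2}\,\alpha_T(x-y)\big|\leq
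 \begin{cases}Ce^{-c|X|}&\text{if }g>0,\\ C|X|^{-1}&\text{if }g=0.\end{cases}
\]
Here $\theta$ is any continuous branch of the angle on the disc of center $X$ and radius $|X|$. If $g>0$, then moreover
\[
 \big|A-\tfrac n2\nabla\theta\big|+|\curl A|+|\cJ_T(u)|\leq Ce^{-c|X|}\quad\text{for }|X|\geq1,\qquad\int_{\R^2}\curl A\,dX=\pi n.
\]
\end{thm}

The flux quantum $\pi$ is half of that of a single particle, as expected for pairs.

The last result concerns the spectrum of $H(u)$ for $n=1$. If $d=3$, we let $H$ be the fiber of $H(u)$ with momentum $p_3$ along the vortex line. If $d=2$, we set $H=H(u)$ and $p_3=0$. In both cases $H$ acts on $L^2(\R^2,\C^2)$. By \eqref{eq:sym} it is reduced by the spaces $\cH_m$, $m\in\Z+\frac12$, of pairs whose components have angular dependence $e^{i(m+1/2)\theta}$ and $e^{i(m-1/2)\theta}$.

\begin{thm}[Core states]\label{thm:core}
Let $n=1$ and $p_3^2<\mu$. Set $k:=(\mu-p_3^2)^{1/2}$, let $\tau_0$ be the value of $2|\hat t|$ on the sphere $|p|^2=\mu$, and assume $\tau_0>0$. There is $c>0$ such that, for small $\ep$, the operator $H$ has no essential spectrum in $(-c\ep,c\ep)$. For every fixed $m\in\Z+\frac12$ and small $\ep$, its restriction to $\cH_m$ has an eigenvalue
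\[
 E_m(\ep)=-m\,\Omega\,\ep^2+o(\ep^2),\qquad\text{as }\ep\to0,
\]
where
\begin{equation}\label{eq:Omega}
 \Omega:=\frac{\displaystyle\int_0^\infty\Big(\frac{\tau_0f}{ks}+\frac b{s^2}\Big)w^2\,ds}{\displaystyle\int_0^\infty w^2\,ds}>0,\qquad w(s):=\exp\Big(-\frac{\tau_0}{2k}\int_0^sf\Big).
\end{equation}
\end{thm}

The first term of $\Omega$ is the formula of \cite{CGM}. The second one is the magnetic contribution, which is also familiar in physics (cf.\ \cite{BKJT}).

\begin{remark}
The condition $\tau_0>0$ is automatic in the situation of Remark \ref{rem:H}. We make no claim about temperatures far from $T_c$ or about stability, and we do not prove that the $E_m$ are the only eigenvalues of size $\ep^2$.
\end{remark}

The strategy for Theorem \ref{thm:ex} comes from the work of Borrelli, Carlone and Tentarelli \cite{BCT} on Dirac standing waves on star graphs, where it is attributed to Stuart. One rescales the equation at a spectral threshold, so that a nonlinear Schr\"odinger problem appears at $\ep=0$. One then shows that the linearized limit problem is injective and is a compact perturbation of an isomorphism, and applies the Implicit Function Theorem.

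Here the threshold is $T_c$ and the limit problem is \eqref{eq:gl}, and three new difficulties arise. First, the nonlinearity is a function of an operator and the vortex does not decay. We therefore work with bounded functions and pointwise kernel estimates, in place of trace norms. Second, the limit is singular, because the linear part of the equation for $\alpha$ is a bounded operator. Lemma \ref{lem:pair} reduces it exactly to a Poisson equation. Third, the current of the normal state has the same order as $\nabla^2A$. Lemma \ref{lem:maxwell} shows that it has a favorable sign at every wave number, which is why $g$ may be arbitrary.

\subsection{Organization of the paper}

The remaining sections have the following content:
\begin{itemize}
\item[(i)] Section \ref{sec:ex} contains the construction of the vortices (Theorem \ref{thm:ex});
\item[(ii)] Section \ref{sec:decay} treats their behavior at infinity (Theorem \ref{thm:decay});
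\item[(iii)] Section \ref{sec:core} treats the core states (Theorem \ref{thm:core});
\item[(iv)] the Appendix establishes the expansion of $\cA_T$ and $\cJ_T$ (Proposition \ref{prop:series}).
\end{itemize}

\section{Proof of Theorem \ref{thm:ex}}\label{sec:ex}

We write the proof for $g>0$. For $g=0$ one sets the magnetic potential equal to zero and deletes its equation everywhere.

\subsection{Expansion at the normal state}

Let $D=-i\nabla_X$ and
\[
 \|u\|_{X,\kappa}:=\sup_{X'\in\R^2}e^{-\kappa|X'-X|}|u(X')|.
\]
The following proposition, proved in the Appendix, states that $\cN:=(\cA_T,\cJ_T)$ is analytic and exponentially local.

\begin{prop}\label{prop:series}
There exist $\kappa\in(0,1)$ and $C_0>0$ with the following property. For $T\in[T_c/2,T_c]$ and $\|u\|<1/C_0$, $\cN(u)$ belongs to $C_b(\R^2,E\times\R^2)$ and
\[
 \cN(u)=\sum_{N\geq1}\cN_N(u,\dots,u).
\]
The maps $\cN_N=(\cA_N,\cJ_N)$ are symmetric, $N$-linear over $\R$ and commute with translations. If $\kappa_i\geq0$, $\sum\kappa_i\leq\kappa$ and $j\in\{0,1,2\}$, then
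\begin{equation}\label{eq:multi}
 e^{\kappa|r|}\big|\partial_T^j\cA_N(u_1,\dots,u_N)(X,r)\big|+\big|\partial_T^j\cJ_N(u_1,\dots,u_N)(X)\big|\leq C_0^N\prod_{i=1}^N\|u_i\|_{X,\kappa_i},
\end{equation}
and $\cN_N$ is given by absolutely convergent integrals whenever the right-hand side is finite. Finally, $\cA_1(u)=L_T(D)V\alpha$, where $L_T(D)$ is the convolution in $(X,r)$ with a kernel in $e^{-\kappa|X|}L^1(\R^2\times\R^d)$, and $\cJ_1(u)$ is the convolution of $(A,\dive A)$ with measures having an exponential moment.
\end{prop}

In particular, the differential of $\cN$ satisfies
\begin{equation}\label{eq:local}
 \big|\cN'(u)v\,(X)\big|\leq C\|v\|_{X,\kappa}\qquad\text{if }\|u\|\leq1/(2C_0).
\end{equation}

The definition of $H(u)$ shows that $\cN$ is covariant under the isometries of the plane. It is also gauge covariant: for a smooth real $\eta=\eta(x_\perp)$ with bounded first and second derivatives,
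\begin{equation}\label{eq:gauge}
 \cN\big(A+\nabla\eta,\,e^{i\eta(x)+i\eta(y)}\alpha\big)=\big(e^{i\eta(x)+i\eta(y)}\cA_T(u),\,\cJ_T(u)\big).
\end{equation}
Complex conjugation gives
\begin{equation}\label{eq:conj}
 \cN(-A,\bar\alpha)=\big(\overline{\cA_T(u)},\,-\cJ_T(u)\big).
\end{equation}
Hence, if $u$ is $n$-symmetric, so is the pair $(\cJ_T(u),\cA_T(u))$. Moreover $\cA_T$ is odd in $\alpha$, $\cJ_T$ is even in $\alpha$, and $\cJ_T(A,0)$ is odd in $A$. Thus $\cA_2$ contains only terms bilinear in $(A,\alpha)$, and $\cJ_2$ only terms quadratic in $\alpha$.

\subsection{The linear terms}

Let $\fW$ be the class of symbols $Y(q)=Y_\infty+\hat\phi(q)$ on $\R^2$, with values in the bounded operators between two Banach spaces, such that $Y_\infty$ is constant and $(1+|X|)^N\phi$ is Bochner integrable for every $N$. This class is closed under products and contains the smooth scalar symbols of order $-2$. For $Y\in\fW$ the operators $Y(\ep D)$ are bounded on $C_b$, uniformly in $\ep$. By Taylor's formula,
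\begin{equation}\label{eq:slow}
 \|(Y(\ep D)-Y(0))\varphi\|_\infty\leq
 \begin{cases}C\ep^{1/2}\|\varphi\|_{C_b^{0,1/2}}&\text{in general},\\[.1cm] C\ep^{7/4}\|\varphi\|_{C_b^{1,3/4}}&\text{if $Y$ is even}.\end{cases}
\end{equation}
We need the following form of Wiener's lemma.

\begin{lemma}\label{lem:wiener}
If $Y=1+\hat\phi\in\fW$ and $Y(q)$ is invertible for every $q$, then $Y^{-1}\in\fW$.
\end{lemma}

\begin{proof}
Here and below $\zeta$ is a smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Define $\phi_R$ by $\hat\phi_R=(1-\zeta(|q|/R))\hat\phi$. For large $R$ we have $\|\phi_R\|_{L^1}<1$, so $(1+\hat\phi_R)^{-1}-1$ is the transform of an integrable function. The difference $Y^{-1}-(1+\hat\phi_R)^{-1}$ is smooth and compactly supported. Hence $Y^{-1}-1$ is the transform of an integrable function. The moments are obtained by iterating the identity $\partial Y^{-1}=-Y^{-1}(\partial Y)Y^{-1}$.
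\end{proof}

From now on $L:=L_{T_c}$, $K:=K_{T_c}$ and $M(q):=1-L(q)V$, which acts on $E$.

\begin{lemma}[Reduction to a Poisson equation]\label{lem:pair}
One has $\Lambda_0>0$. Moreover, there are symbols $Y_1,Y_2,Y_3\in\fW$, with values in $E$, $\cL(E)$ and $E^*$ respectively, such that $Y_1$ is even, $Y_1(0)=\alpha_*$, $Y_3(0)=\langle t,\cdot\,\rangle$, and the following holds. For $\alpha,F\in C_b(\R^2,E)$, one has $M(D)\alpha=F$ if and only if there is $\Psi\in C_b(\R^2,\C)$ with
\begin{equation}\label{eq:poisson}
 -\Lambda_0\nabla^2\Psi=Y_3(D)F,\qquad\alpha=Y_1(D)\Psi+Y_2(D)F.
\end{equation}
In that case $\Psi=(1-\Lambda_0\nabla^2)^{-1}\langle t,\alpha\rangle$. The operators $Y_j(D)$ commute with the isometries of the plane and with complex conjugation.
\end{lemma}

\begin{proof}
\emph{Step (i): positivity.} We use an elementary inequality which also appears in \cite{FHL}. With $\vartheta_\pm=\tanh(\xi_\pm/2T_c)$ and $K_\pm=\xi_\pm/\vartheta_\pm$,
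\[
 P_q(p):=\frac1{L(q)}-\frac{K_++K_-}2=\frac{(\vartheta_+^2-\vartheta_-^2)(K_+-K_-)}{2(\vartheta_++\vartheta_-)^2}.
\]
Both $\vartheta_\pm^2$ and $K_\pm$ are functions of $|\xi_\pm|$ with positive derivative on $(0,\infty)$, and $\xi_+-\xi_-=2p\cdot q$. Hence $P_q>0$ almost everywhere if $q\neq0$. Also, $P_q(p)/|q|^2$ has a positive limit for almost every $p$ when $q\to0$ along a fixed ray. Since $K_\pm-V=e^{\mp iq\cdot r/2}(K-V)e^{\pm iq\cdot r/2}\geq0$, we get
\begin{equation}\label{eq:pos}
 L(q)^{-1}-V\geq P_q(p).
\end{equation}
For $|q|\leq1$ one has $|L(q)^{-1}-K|\leq C|q|^2$ uniformly in $p$. Indeed, $L(q)^{-1}$ is smooth and even in $q$, and for large $p$ it equals $\xi(p)+|q|^2/4$ up to exponentially small terms. Since $t=K\alpha_*$, it follows that
\[
 1-\ell(q)=\big\langle\alpha_*,KL(q)\big(L(q)^{-1}-K\big)\alpha_*\big\rangle=\big\langle\alpha_*,\big(L(q)^{-1}-V\big)\alpha_*\big\rangle+O(|q|^4).
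\]
Now \eqref{eq:pos} and Fatou's lemma give $\Lambda_0>0$.

\smallskip
\emph{Step (ii): a scalar symbol.} Let $\widetilde M(q):=M(q)+L(q)t\,\langle t,\cdot\,\rangle$. Since $L(q)$ is the convolution with an integrable function and $V$ decays, $\widetilde M(q)-1$ is compact on $E$. If $\widetilde M(q)\varphi=0$, then $\varphi\in H^2(\R^d)$ and
\[
 \big\langle\varphi,(L(q)^{-1}-V)\varphi\big\rangle_{L^2}+|\langle t,\varphi\rangle|^2=0.
\]
This forces $\varphi=0$, by \eqref{eq:pos} if $q\neq0$ and by (H) if $q=0$. So $\widetilde M(q)$ is invertible, and $\widetilde M^{-1}\in\fW$ by Lemma \ref{lem:wiener}. The same argument shows that $M(q)$ is injective for $q\neq0$. Set
\[
 Y_1(q):=\widetilde M(q)^{-1}L(q)t,\qquad\fm(q):=1-\langle t,Y_1(q)\rangle,
\]
so that
\begin{equation}\label{eq:MY}
 M(q)Y_1(q)=\fm(q)L(q)t.
\end{equation}
If $\fm(q)=0$ and $q\neq0$, then $Y_1(q)=0$, which contradicts the definition of $\fm$. Thus $\fm(q)\neq0$ for $q\neq0$.

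Next, $M(0)\alpha_*=0$ and $\langle t,M(0)\,\cdot\,\rangle=0$. Therefore $Y_1(0)=\alpha_*$ and $\langle t,\widetilde M(0)^{-1}\cdot\,\rangle=\langle t,\cdot\,\rangle$. All these symbols are even, so pairing \eqref{eq:MY} with $t$ gives
\[
 \fm(q)\ell(q)=\langle t,M(q)\alpha_*\rangle+O(|q|^4)=1-\ell(q)+O(|q|^4).
\]
Hence $\fm(q)=\Lambda_0|q|^2+O(|q|^4)$. As $\fm$ is smooth and radial, $\fm/|q|^2$ is smooth. Consequently
\[
 \widetilde\fm(q):=\fm(q)\,\frac{1+\Lambda_0|q|^2}{\Lambda_0|q|^2}
\]
belongs to $\fW$, has no zeros, and equals $1$ at the origin and at infinity. By Lemma \ref{lem:wiener} the symbols
\[
 Y_3:=\widetilde\fm^{-1}\langle t,\widetilde M^{-1}\cdot\,\rangle,\qquad Y_2:=\widetilde M^{-1}+Y_1Y_3
\]
belong to $\fW$.

\smallskip
\emph{Step (iii): equivalence.} The equation $M(D)\alpha=F$ holds if and only if, for some $\Theta\in C_b(\R^2,\C)$,
\[
 \alpha=\widetilde M(D)^{-1}F+Y_1(D)\Theta,\qquad\fm(D)\Theta=\langle t,\widetilde M(D)^{-1}F\rangle,
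\]
and then $\Theta=\langle t,\alpha\rangle$. Write $\Theta=(1-\Lambda_0\nabla^2)\Psi$ with $\Psi$ bounded. Then $\fm(D)\Theta=\widetilde\fm(D)(-\Lambda_0\nabla^2\Psi)$. So the second equation means $-\Lambda_0\nabla^2\Psi=Y_3(D)F$, that is $\Theta=\Psi+Y_3(D)F$, and we obtain \eqref{eq:poisson}. The symmetries are inherited from those of $L$, $V$ and $t$.
\end{proof}

\begin{lemma}[Diamagnetism of the normal state]\label{lem:maxwell}
If $\dive A=0$ and $T=T_c$, then $\cJ_1(u)=-\Pi(D)A$, where
\begin{equation}\label{eq:Pi}
 \Pi(q)=2\int_0^1\!\!\int\Big[\nu_{T_c}(\xi)-\nu_{T_c}\big(\xi+\lambda(1-\lambda)|q|^2\big)\Big]\dpp\,d\lambda\geq0.
\end{equation}
The symbol $Y_4:=(1+g\Pi/|q|^2)^{-1}$ belongs to $\fW$, and $Y_4(0)=(1+g\chi)^{-1}$.
\end{lemma}

\begin{proof}
The field $A$ is the rotated gradient of a function of at most linear growth, and $\cJ_1$ is a convolution. It is therefore enough to compute its symbol on $A=e^{iq\cdot X}\mathbf e$, with $\mathbf e\perp q$ a unit vector of $\R^2$. Write $\nu=\nu_{T_c}$ and denote divided differences by square brackets. First order perturbation theory gives $\cJ_1=-\Pi(q)A$ with
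\[
 \Pi(q)=\int\Big(2\nu(\xi)+4(p\cdot\mathbf e)^2\,\nu[\xi_+,\xi_-]\Big)\dpp.
\]
The components orthogonal to $\mathbf e$ vanish, since their integrands are odd in $p\cdot\mathbf e$. Now
\[
 \nu[\xi_+,\xi_-]=\int_0^1\nu'\Big(\xi\big(p+(\lambda-\tfrac12)q\big)+\lambda(1-\lambda)|q|^2\Big)d\lambda.
\]
A translation of $p$ along $q$ and an integration by parts along $\mathbf e$ give \eqref{eq:Pi}.

The function $z\mapsto\int\nu(\xi+z)\,dp$ and its derivatives decay exponentially as $z\to+\infty$. So $\Pi/|q|^2$ is a smooth nonnegative symbol of order $-2$, and its value at $0$ is $\chi$. Lemma \ref{lem:wiener} concludes the proof.
\end{proof}

\subsection{Rescaling the BdG equations}

Define the real Banach spaces
\begin{align*}
 \cY&:=\big\{U=(\psi,a)\in C_b(\R^2,\C\times\R^2):\ U\text{ has the form \eqref{eq:vortex} with real profiles}\big\},\\
 \cX&:=\big\{U\in\cY:\ \nabla^2U\in\cY\big\},\\
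 \cZ&:=\big\{\rho\in C_b(\R^2,E):\ \rho\text{ satisfies \eqref{eq:sym}}\big\}.
\end{align*}
The space $\cX$ carries the graph norm, and $\cX\hookrightarrow C_b^{1,3/4}$ by interior elliptic estimates. With $(U,\rho)\in\cX\times\cZ$ we associate the $n$-symmetric configuration
\begin{equation}\label{eq:scaling}
 u_\ep[U,\rho](X):=\ep\,\big(a,\ \psi\alpha_*+\ep^{3/2}\rho\big)(\ep X).
\end{equation}
For $u=(A,\alpha)=u_\ep[U,\rho]$ and $T=T_c(1-\ep^2)$, define $F_1^\ep$ and $F_2^\ep$ by
\[
 \cA_T(u)-L(D)V\alpha=\ep^3F_1^\ep(\ep\,\cdot\,),\qquad\cJ_T(u)+\Pi(D)A=\ep^3F_2^\ep(\ep\,\cdot\,).
\]
By Lemmas \ref{lem:pair} and \ref{lem:maxwell}, $u$ solves \eqref{eq:bdg} as soon as $(U,\rho)$ is a zero of the map
\begin{equation}\label{eq:F}
 \cF_\ep(U,\rho):=\begin{pmatrix}
 -\Lambda_0\nabla^2\psi-Y_3(\ep D)F_1^\ep\\[.1cm]
 -\nabla^2a-gY_4(\ep D)F_2^\ep\\[.1cm]
 \rho-\ep^{-3/2}\big(Y_1(\ep D)-\alpha_*\big)\psi-\ep^{1/2}Y_2(\ep D)F_1^\ep
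 \end{pmatrix}\in\cY\times\cZ.
\end{equation}
On any bounded subset of $\cX\times\cZ$, this map is well defined and $C^1$ for small $\ep$. In this subsection, $O(\ep^\beta)$ denotes a map that is bounded by $C\ep^\beta$ in the supremum norm, together with its differential in $(U,\rho)$, on bounded sets.

\begin{lemma}\label{lem:exp}
One has
\[
 F_1^\ep=Q(U)+O(\ep^{1/2}),\qquad F_2^\ep=4\Lambda_0\re\big(\bar\psi\,(p-2a)\psi\big)+O(\ep^{1/2}).
\]
Here $Q(U)$ is a polynomial in $\psi,\bar\psi,a$ and their first derivatives, with coefficients in $E$, and
\begin{equation}\label{eq:Q}
 \langle t,Q(U)\rangle=\Lambda_1\psi-\Lambda_2|\psi|^2\psi-4\Lambda_0|a|^2\psi+4\Lambda_0\,a\cdot p\psi.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step (i): plane waves.} Let $A$ be constant and let $\alpha=\varphi\in E$ be independent of $X$. Then $H(u)$ is the Fourier multiplier
\[
 \begin{pmatrix}\lambda_1&\hat\Delta\\ \overline{\hat\Delta}&-\lambda_2\end{pmatrix},\qquad\lambda_1=\xi(p-A),\quad\lambda_2=\xi(p+A),\quad\hat\Delta=-2\widehat{V\varphi}.
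\]
By parity, $\cJ_T(A,0)=0$ and $\cJ_T(0,\varphi)=0$. Moreover,
\begin{equation}\label{eq:gap}
 \widehat{\cA_T(0,\varphi)}=2T\sum_{\omega\in\pi T(2\Z+1)}\frac{\widehat{V\varphi}}{\omega^2+\xi^2+4|\widehat{V\varphi}|^2}.
\end{equation}
Regard $L_T(2A)=-2\nu_T[\lambda_1,-\lambda_2]$ as a function of $\lambda_1,\lambda_2$. The part of $\cA_T$ that is linear in $\varphi$ is $L_T(2A)V\varphi$, and the part of $\gamma$ that is quadratic in $\varphi$ is $-\frac12|\hat\Delta|^2\partial_{\lambda_1}L_T$. Take $T=T_c$ and $\varphi=\psi\alpha_*$ with $\psi\in\C$. The part of the current that is quadratic in $\varphi$ is then
\[
 -4|\psi|^2\int\hat t^{\,2}\,(p-A)\,\partial_{\lambda_1}L\dpp=|\psi|^2\,\nabla_A\big[\ell(2A)\big],
\]
because $p\mapsto-p$ exchanges $\lambda_1$ and $\lambda_2$.

By \eqref{eq:gauge}, the configuration $(A,e^{iq\cdot X}\psi\alpha_*)$ is a gauge transform of $(A-q/2,\psi\alpha_*)$. Hence, for this configuration and $T=T_c$,
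\begin{equation}\label{eq:plane}
\begin{split}
 \langle t,\cA_T\rangle&=\big(1-\Lambda_0|q-2A|^2+O(|q-2A|^4)\big)e^{iq\cdot X}\psi+O(|\psi|^3),\\
 \cJ_T&=\big(4\Lambda_0(q-2A)+O(|q-2A|^3)\big)|\psi|^2+O(|\psi|^4).
\end{split}
\end{equation}
We also see that $\cJ_1$ and $\cN_2$ vanish on constant configurations, for every $T$.

\smallskip
\emph{Step (ii): Taylor expansion.} Fix $X_0\in\R^2$ and write
\[
 u(\ep^{-1}X_0+X)=\ep v_0+\ep^2v_1(X)+\ep^{5/2}v_2(X),
\]
where $v_0=(a,\psi\alpha_*)(X_0)$ and $v_1(X)=X\cdot\nabla(a,\psi\alpha_*)(X_0)$. The magnetic parts of $v_0,v_1,v_2$ are divergence free, and $|v_2(X)|\leq C(1+|X|)^{3/2}\|(U,\rho)\|$. Apply \eqref{eq:multi} with $\kappa_i=\kappa/3$ for $N\leq3$ and with $\kappa_i=0$ for $N\geq4$. Since $\cN_2(v_0,v_0)=0$, we obtain
\begin{equation}\label{eq:taylor}
 (F_1^\ep,F_2^\ep)(X_0)=-T_c\,\partial_T\cN_1(v_0)+\cN_3(v_0,v_0,v_0)+2\cN_2(v_0,v_1)+O(\ep^{1/2}),
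\end{equation}
where the right-hand side is evaluated at $X=0$ and $T=T_c$. The error is a geometrically convergent sum of bounded multilinear expressions in $(U,\rho)$, so its differential obeys the same bound. Formula \eqref{eq:taylor} defines $Q$.

\smallskip
\emph{Step (iii): the coefficients.} The first two terms in \eqref{eq:taylor} involve only constant configurations. By \eqref{eq:gap} and \eqref{eq:plane}, they contribute $\Lambda_1\psi-\Lambda_2|\psi|^2\psi-4\Lambda_0|a|^2\psi$ to $\langle t,Q\rangle$, and $-8\Lambda_0|\psi|^2a$ to the current.

The term $2\langle t,\cA_2(v_0,v_1)\rangle$ has two parts. The first is bilinear in $(a,\nabla\psi)$. Differentiating \eqref{eq:plane} at $q=0$, which is allowed by \eqref{eq:multi}, shows that it equals $4\Lambda_0\,a\cdot p\psi$. The second is $\psi$ times a linear function of the traceless matrix $\nabla a$, invariant under conjugation by $O(2)$. Averaging over $O(2)$ shows that it is zero.

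Finally, by invariance under constant phases, $2\cJ_2(v_0,v_1)=\re(\bar\psi\,B\nabla\psi)$ for a complex matrix $B$. By \eqref{eq:conj} this vanishes for real $\psi$, so $\re B=0$. Then \eqref{eq:plane} gives $B=-4i\Lambda_0$.
\end{proof}

Let $\cG:\cX\to\cY$ be the map given by the left-hand sides minus the right-hand sides of \eqref{eq:gl}. The main terms in Lemma \ref{lem:exp} are bounded in $C_b^{0,1/2}$. Hence \eqref{eq:slow} and the values of $Y_1(0),Y_3(0),Y_4(0)$ give
\begin{equation}\label{eq:limit}
 \cF_\ep(U,\rho)=\big(\cG(U)+O(\ep^{1/2}),\ \rho+O(\ep^{1/4})\big).
\end{equation}
Accordingly, we set $\cF_0(U,\rho):=(\cG(U),\rho)$.

\subsection{Solutions of the rescaled problem}

\subsubsection{Solutions for $\ep=0$}

The vortex $U_0$ is a bounded solution of \eqref{eq:gl}, so all its derivatives are bounded by elliptic estimates. Hence $U_0\in\cX$ and $\cF_0(U_0,0)=0$. By interpolation, $\psi_0-f_\infty e^{in\theta}$ and $a_0$ tend to zero at infinity together with all their derivatives.

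\subsubsection{Solutions for small $\ep$}

To continue this solution we need the following proposition.

\begin{prop}\label{prop:iso}
The differential $\cG'(U_0):\cX\to\cY$ is an isomorphism.
\end{prop}

Nondegeneracy under radial perturbations of finite energy is known, see \cite{GS}. We need it for bounded perturbations and give a direct proof.

\begin{lemma}\label{lem:inj}
The operator $\cG'(U_0)$ is injective.
\end{lemma}

\begin{proof}
An element of the kernel has the form $(z_1e^{in\theta},\frac n2z_2\nabla\theta)$, where $z_1$ and $z_2/s$ are real, bounded and smooth on $(0,\infty)$. The linearization of \eqref{eq:radial} can be written as
\begin{equation}\label{eq:lin}
 -(P_1z_1')'+W_1z_1-Wz_2=0,\qquad-(P_2z_2')'+W_2z_2-Wz_1=0,
\end{equation}
with
\begin{gather*}
 P_1=\Lambda_0s,\qquad P_2=\frac{\Lambda_0n^2}{\sigma s},\qquad W=\frac{2\Lambda_0n^2f(1-b)}s>0,\\
 W_1=\frac{\Lambda_0n^2(1-b)^2}s+s(3\Lambda_2f^2-\Lambda_1),\qquad W_2=\sigma P_2f^2.
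\end{gather*}
Let $(y_1,y_2):=(sf',sb')$, whose components are positive. Differentiate at $\lambda=1$ the equations satisfied by $(f(\lambda s),b(\lambda s))$. This shows that the left-hand sides of \eqref{eq:lin}, evaluated at $(y_1,y_2)$, equal
\[
 R_1=2sf(\Lambda_1-\Lambda_2f^2)>0,\qquad R_2=2\sigma P_2f^2(1-b)>0.
\]
For $v_j=y_j\eta_j$ Lipschitz and compactly supported in $(0,\infty)$, integration by parts gives
\begin{align*}
 I(v)&:=\int_0^\infty\Big(\sum_j\big(P_j(v_j')^2+W_jv_j^2\big)-2Wv_1v_2\Big)ds\\
 &=\int_0^\infty\Big(\sum_j\big(P_jy_j^2(\eta_j')^2+R_jy_j\eta_j^2\big)+Wy_1y_2(\eta_1-\eta_2)^2\Big)ds\geq\sum_j\int_0^\infty\frac{R_j}{y_j}v_j^2\,ds.
\end{align*}
Choose $v_j=\zeta_Nz_j$ with $\zeta_N(s)=(1-|\log s|/N)_+$. By \eqref{eq:lin},
\[
 I(v)=\int_0^\infty(\zeta_N')^2\big(P_1z_1^2+P_2z_2^2\big)ds\leq C\int_0^\infty(\zeta_N')^2\,s\,ds=\frac{2C}N.
\]
Letting $N\to\infty$ we get $z_1=z_2=0$. If $g=0$, the same argument applies to the first equation alone, with $b=z_2=y_2=0$.
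\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:iso}]
For $(\psi,a)\in\cX$ the symmetry implies
\[
 \psi_0^2\,\bar\psi=f^2\psi,\qquad\re\big(\bar\psi_0(p-2a_0)\psi\big)=\re\big(\bar\psi\,(p-2a_0)\psi_0\big).
\]
Therefore
\[
 \cG'(U_0)(\psi,a)=\begin{pmatrix}
 \Lambda_0(p-2a_0)^2\psi+(3\Lambda_2f^2-\Lambda_1)\psi-4\Lambda_0\,a\cdot(p-2a_0)\psi_0\\[.1cm]
 -\nabla^2a+\sigma f^2a-\sigma\re\big(\bar\psi\,(p-2a_0)\psi_0\big)
 \end{pmatrix}.
\]
This is the sum of $\diag(-\Lambda_0\nabla^2+2\Lambda_1,\,-\nabla^2+\sigma f_\infty^2)$, which is an isomorphism from $\cX$ to $\cY$, and of a first order operator whose coefficients are continuous and vanish at infinity. The latter is compact by the Arzel\`a--Ascoli theorem. So $\cG'(U_0)$ is Fredholm of index zero, and Lemma \ref{lem:inj} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
By Proposition \ref{prop:iso}, $\cL_0:=\cF_0'(U_0,0)$ is invertible. By \eqref{eq:limit} there are $\ep_0>0$ and a closed ball $\cU\subset\cX\times\cZ$, centered at $(U_0,0)$, such that
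\begin{equation}\label{eq:half}
 \big\|\cL_0^{-1}\cF_\ep'(U,\rho)-1\big\|\leq\tfrac12,\qquad(U,\rho)\in\cU,\quad0<\ep<\ep_0.
\end{equation}
Moreover $\cF_\ep(U_0,0)=O(\ep^{1/4})$. As in the Implicit Function Theorem, $\mathrm{id}-\cL_0^{-1}\cF_\ep$ is then a contraction of $\cU$ for small $\ep$. So $\cF_\ep$ has a unique zero $(U_\ep,\rho_\ep)\in\cU$, at distance $O(\ep^{1/4})$ from the center. By \eqref{eq:limit} we have $\cG(U_\ep)=O(\ep^{1/2})$, whence $\|U_\ep-U_0\|_\cX\leq C\ep^{1/2}$. This proves (i).

For (ii), repeat the construction with $a=0$, with $\psi$ a real constant and with $\rho$ a real radial element of $E$. This class is preserved by the first and third components of \eqref{eq:F}, and the current vanishes on it. Lemma \ref{lem:exp} holds with the same proof, and the limit equation $\Lambda_2\psi^3=\Lambda_1\psi$ has the simple root $f_\infty$. We obtain a solution
\begin{equation}\label{eq:bulk}
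 \alpha_T=\ep\big(\psi_T\alpha_*+\ep^{3/2}\rho_T\big),\qquad|\psi_T-f_\infty|\leq C\ep^{1/2},\qquad\|\rho_T\|_\infty\leq C\ep^{1/4},
\end{equation}
as required.
\end{proof}

\section{Proof of Theorem \ref{thm:decay}}\label{sec:decay}

In this section $\ep$ is small and fixed, constants may depend on $\ep$, and $u=u_\ep[U_\ep,\rho_\ep]$ is the vortex. The decay of $\alpha$ and $\alpha_T$ in $r$ follows from \eqref{eq:bdg} and \eqref{eq:multi}. If $g>0$, the vortex is a fixed point of the map
\[
 \Phi(A,\alpha):=\Big((1-\nabla^2)^{-1}\big(A+g\cJ_T(A,\alpha)\big),\ \cA_T(A,\alpha)\Big),
\]
which acts on small $n$-symmetric configurations. If $g=0$, we keep only the second component.

We compare $u$ with the expected asymptotic state. For $X\neq0$ define $u^\infty=(A^\infty,\alpha^\infty)$ by
\[
 A^\infty:=\begin{cases}\frac n2\nabla\theta&\text{if }g>0,\\0&\text{if }g=0,\end{cases}\qquad
 \alpha^\infty(x,y):=\zeta\Big(\frac{|r|}{|X|}\Big)\,e^{in(\theta(x_\perp)+\theta(y_\perp))/2}\,\alpha_T(r),
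\]
with $\theta$ as in the statement of the theorem. The phase does not depend on the choice of the branch, $u^\infty$ is $n$-symmetric, and
\begin{equation}\label{eq:phase}
 \sup_r\big|\alpha^\infty(X,r)-e^{in\theta(X)}\alpha_T(r)\big|\leq C|X|^{-1}.
\end{equation}

\begin{lemma}\label{lem:comp}
There is $(\widetilde U,\tilde\rho)\in\cU$ such that $\tilde u=(\tilde A,\tilde\alpha):=u_\ep[\widetilde U,\tilde\rho]$ equals $u^\infty$ for large $|X|$. Moreover, $|(\Phi(\tilde u)-\tilde u)(X)|$ is bounded by $Ce^{-c|X|}$ if $g>0$, and by $C(1+|X|)^{-1}$ if $g=0$.
\end{lemma}

\begin{proof}
With $\zeta_R=\zeta(|X|/R)$, set
\begin{align*}
 \widetilde U&:=\zeta_RU_0+(1-\zeta_R)\big(\psi_Te^{in\theta},A^\infty\big),\\
 \tilde\rho&:=(1-\zeta_R)\Big(e^{in\theta}\rho_T+\ep^{-5/2}\big(\alpha^\infty-e^{in\theta}\alpha_T\big)(\,\cdot\,/\ep)\Big).
\end{align*}
Then $\tilde u=u^\infty$ for $|X|\geq R/\ep$. By \eqref{eq:bulk} and \eqref{eq:phase}, the upper limit as $R\to\infty$ of the distance between $(\widetilde U,\tilde\rho)$ and $(U_0,0)$ is at most a fixed multiple of $\ep^{1/4}$. The ball $\cU$ does not depend on $\ep$, so $(\widetilde U,\tilde\rho)\in\cU$ if $\ep$ is small and $R$ is large.

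Now let $|X_0|$ be large. Using a branch of $\theta$ on the disc of center $X_0$ and radius $|X_0|$, define on $\R^2$ the smooth function
\[
 \eta(X):=\frac n2\Big(\theta(X_0)+\zeta\Big(\frac{2|X-X_0|}{|X_0|}\Big)\big(\theta(X)-\theta(X_0)\big)\Big).
\]
It equals $n\theta/2$ for $|X-X_0|\leq|X_0|/4$, and $|\nabla\eta|+|\nabla^2\eta|\leq C/|X_0|$. So the configuration
\[
 u^\eta=(\nabla\eta,\alpha^\eta),\qquad\alpha^\eta:=e^{i\eta(x)+i\eta(y)}\alpha_T,
\]
is small, and $\cN(u^\eta)=(\alpha^\eta,0)$ by \eqref{eq:gauge}.

Let $g>0$ and $|X-X_0|\leq|X_0|/8$. Then $\tilde A=\nabla\eta$. Also $\tilde\alpha=\alpha^\eta$ for $|r|\leq|X_0|/4$, while both are exponentially small in $|X_0|$ for larger $|r|$. Hence $\|\tilde u-u^\eta\|_{X_0,\kappa}\leq Ce^{-c|X_0|}$, and \eqref{eq:local} gives
\begin{equation}\label{eq:res}
 \sup_r\big|(\cA_T(\tilde u)-\tilde\alpha)(X_0,r)\big|+\big|\cJ_T(\tilde u)(X_0)\big|\leq Ce^{-c|X_0|}.
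\end{equation}
The first component of $\Phi(\tilde u)-\tilde u$ is $(1-\nabla^2)^{-1}(\nabla^2\tilde A+g\cJ_T(\tilde u))$. It decays exponentially too, because $\nabla^2\tilde A$ is bounded and compactly supported.

If $g=0$, then $\|\tilde u-u^\eta\|_{X_0,\kappa}\leq C/|X_0|$, and the claim follows in the same way.
\end{proof}

Let $\cS:=\int_0^1\Phi'(\tilde u+\lambda(u-\tilde u))\,d\lambda$, so that
\begin{equation}\label{eq:diff}
 (1-\cS)(u-\tilde u)=\Phi(\tilde u)-\tilde u.
\end{equation}

\begin{lemma}\label{lem:apriori}
There is $C_1>0$ such that $\|v\|\leq C_1\|(1-\cS)v\|$ for every $n$-symmetric configuration $v$.
\end{lemma}

\begin{proof}
Let $z:=(1-\cS)v$ and $v^\flat=(A^\flat,\alpha^\flat):=v-z$. Then $v^\flat=\cS v^\flat+\cS z$. Denoting by $[\,\cdot\,]$ the average over the segment from $\tilde u$ to $u$, this reads
\[
 \alpha^\flat=[\cA_T']v^\flat+z_1,\qquad-\nabla^2A^\flat=g[\cJ_T']v^\flat+z_2,\qquad\|z_1\|_\infty+\|z_2\|_\infty\leq C\|z\|.
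\]
Apply Lemmas \ref{lem:pair} and \ref{lem:maxwell} to these equations and rescale. We find that $v^\flat=u_\ep[U,\rho]$ for some $(U,\rho)\in\cX\times\cZ$ with $\|[\cF_\ep'](U,\rho)\|\leq C\|z\|$. Since \eqref{eq:scaling} is linear, the last average is taken over the segment from $(\widetilde U,\tilde\rho)$ to $(U_\ep,\rho_\ep)$, which lies in $\cU$. By \eqref{eq:half} the operator $[\cF_\ep']$ is invertible. Hence $\|v^\flat\|\leq C\|z\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
We use the conjugation argument of Combes and Thomas \cite{CT}. Let $\beta$ be a bounded radial function with Lipschitz constant at most $\delta\leq\kappa/2$. Multiplication by $e^{\pm\beta}$ preserves $n$-symmetry. By \eqref{eq:local} and $\kappa<1$, we have $|\cS v(X)|\leq C\|v\|_{X,\kappa}$. Therefore
\[
 \big|(e^\beta\cS e^{-\beta}-\cS)v\,(X)\big|\leq C\big\|(e^{\beta(X)-\beta}-1)v\big\|_{X,\kappa}\leq C_2\delta\|v\|,
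\]
with $C_2$ independent of $\beta$. If $C_1C_2\delta\leq\frac12$, then \eqref{eq:diff} and Lemma \ref{lem:apriori} yield
\[
 \|e^\beta(u-\tilde u)\|\leq2C_1\big\|e^\beta(\Phi(\tilde u)-\tilde u)\big\|.
\]
Take $\beta=\min\{\delta|X|,N\}$ if $g>0$, and $\beta=\min\{\log(1+\delta|X|),N\}$ if $g=0$. For small $\delta$, Lemma \ref{lem:comp} bounds the right-hand side uniformly in $N$. Letting $N\to\infty$ proves the estimates for $\alpha$ and $A$.

Let $g>0$. By \eqref{eq:local} and \eqref{eq:res}, the current $\cJ_T(u)$ decays exponentially. Since $-\nabla^2(A-A^\infty)=g\cJ_T(u)$ away from the origin, interior estimates show that $\curl A=\curl(A-A^\infty)$ decays exponentially as well. Finally, Stokes' theorem gives
\[
 \int_{\R^2}\curl A\,dX=\lim_{R\to\infty}\oint_{|X|=R}A\cdot dX=\pi n.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:core}}\label{sec:core}

In this section $x,r\in\R^2$ and $h_A=(p-A)^2-k^2$. By \eqref{eq:sol}, the off-diagonal entry of $H$ has the kernel
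\begin{equation}\label{eq:Delta}
 \Delta(x,y)=\ep\,\psi_\ep(\ep X)\,\check\tau(r)+O(\ep^{5/2}e^{-c|r|}).
\end{equation}
Here $\check\tau$ is real, radial and exponentially decaying. Its Fourier transform $\tau(|p|)$ equals $-2\hat t(p)$ if $d=2$, and $-2\hat t(p,p_3)$ if $d=3$. Conjugating $H$ by $\diag(1,-1)$ if necessary, we may assume that $\tau(k)=-\tau_0$.

\subsection{The essential spectrum}

\begin{lemma}\label{lem:ess}
There is $c>0$ such that $H$ has no essential spectrum in $(-c\ep,c\ep)$ for small $\ep$.
\end{lemma}

\begin{proof}
Let $H_T$ be the operator associated in the same way with the solution $(0,\alpha_T)$. It is a Fourier multiplier with eigenvalues $\pm\big((|p|^2-k^2)^2+\hat\Delta_T^2\big)^{1/2}$, where $\hat\Delta_T=\ep(f_\infty\tau+o(1))$ uniformly in $p$. Since $\tau(k)\neq0$, it has no spectrum in $(-c\ep,c\ep)$.

Let $\Theta$ be a smooth function equal to $e^{-i\theta}$ for $|x|\geq1$, and let $Z=\diag(\Theta,1)$. The diagonal entries of $H_TZ-ZH$ are first order operators with coefficients vanishing at infinity. By Theorem \ref{thm:decay}, the off-diagonal entries have bounded kernels that are $o(1)e^{-c|r|}$ as $|X|\to\infty$. So $H_TZ-ZH$ is compact from $H^2$ to $L^2$. A singular Weyl sequence $(\Psi_j)$ for $H$ tends to zero weakly in $H^2$, hence $\|Z\Psi_j\|_{L^2}\to1$ and $(Z\Psi_j)$ is a Weyl sequence for $H_T$. Thus the essential spectrum of $H$ is contained in the spectrum of $H_T$.
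\end{proof}

\subsection{Approximate eigenfunctions}

Let $l=m-\frac12$ and $s=\ep|x|$. We write $J_j$ for the Bessel function $J_j(k|x|)$ and set $B_j:=J_je^{ij\theta}$. Each $B_j$ is a superposition of plane waves with $|p|=k$, and
\begin{equation}\label{eq:bessel}
 \partial_{|x|}J_l=-kJ_{l+1}+\frac l{|x|}J_l,\qquad\partial_{|x|}J_{l+1}=kJ_l-\frac{l+1}{|x|}J_{l+1}.
\end{equation}
The large-argument asymptotics of $J_j$ give $|J_j|\leq C(1+|x|)^{-1/2}$ and, for $z\in L^2(0,\infty)$,
\begin{equation}\label{eq:norm}
 \ep\,\|z(s)J_j\|_{L^2(\R^2)}^2\leq C\|z\|_{L^2(0,\infty)}^2,\qquad\lim_{\ep\to0}\ep\,\|z(s)J_j\|_{L^2(\R^2)}^2=\frac2k\|z\|_{L^2(0,\infty)}^2.
\end{equation}
Our trial functions will have norm of order $\ep^{-1/2}$. Accordingly, $\simeq$ denotes equality up to $o(\ep^{3/2})$ in $L^2(\R^2)$.

Let $w_\ep$ be defined as $w$ in \eqref{eq:Omega}, with $f_\ep$ in place of $f$. For $c_\pm\in C_c^\infty(0,\infty)$ set
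\[
 \Psi_0:=w_\ep(s)\begin{pmatrix}B_{l+1}\\B_l\end{pmatrix},\qquad
 \Psi_1:=\ep\begin{pmatrix}c_+(s)\,e^{i\theta}B_l\\c_-(s)\,e^{-i\theta}B_{l+1}\end{pmatrix}.
\]
Both belong to $\cH_m\cap H^2$. The function $\Psi_0$ is essentially the one proposed in \cite{CGM}.

\begin{lemma}\label{lem:quasi}
There is $R_1\in L^2(0,\infty)$ such that, with $R_0:=-m\big(\frac{\tau_0f}{ks}+\frac b{s^2}\big)w$,
\[
 H\Psi_0\simeq\ep^2\begin{pmatrix}(R_0+R_1)B_{l+1}\\(R_0-R_1)B_l\end{pmatrix},\qquad
 H\Psi_1\simeq\ep^2\begin{pmatrix}(2kc_+'-\tau_0fc_-)B_{l+1}\\(2kc_-'-\tau_0fc_+)B_l\end{pmatrix}.
\]
\end{lemma}

\begin{proof}
Testing on plane waves shows that $\check\tau*B_j=-\tau_0B_j$ and $(r\check\tau)*B_j=k^{-1}\tau'(k)\nabla B_j$. Let $z\in C^2(\R^2)$ decay exponentially together with its first two derivatives. Use \eqref{eq:Delta} and expand $\psi_\ep(\ep x-\ep r/2)\,z(\ep x-\ep r)$ to first order in $r$. Since $\psi_\ep$ is bounded in $C_b^{1,3/4}$, we obtain
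\begin{equation}\label{eq:Dz}
 \Delta\big(z(\ep\,\cdot\,)B_j\big)=-\ep\tau_0(\psi_\ep z)(\ep x)B_j-\ep^2\frac{\tau'(k)}k\big(\tfrac12z\nabla\psi_\ep+\psi_\ep\nabla z\big)(\ep x)\cdot\nabla B_j+O_{L^2}(\ep^2).
\end{equation}
The same formula holds for $\Delta^*$, with $\bar\psi_\ep$ in place of $\psi_\ep$.

We apply this to $z=w_\ep(|\cdot|)$. This is allowed, uniformly in $\ep$, because $f_\ep(0)=0$ and $f_\ep\to f$ in $C_b^1$. In the next formulas we drop the index $\ep$ from $f_\ep,b_\ep,w_\ep$ and put $N:=\tau'(k)(\frac12f'w+fw')$. The functions $jJ_j/|x|$ belong to $L^2(\R^2)$. So, in \eqref{eq:Dz}, the angular part of $\nabla B_j$ and the last terms of \eqref{eq:bessel} are negligible, and
\begin{align*}
 \Delta(wB_l)&\simeq\big(-\ep\tau_0fwJ_l+\ep^2NJ_{l+1}\big)e^{i(l+1)\theta},\\
 \Delta^*(wB_{l+1})&\simeq\big(-\ep\tau_0fwJ_{l+1}-\ep^2NJ_l\big)e^{il\theta}.
\end{align*}
Since $A=\frac12b(s)\nabla\theta$, formula \eqref{eq:bessel} gives the exact identities
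\begin{align*}
 h_A(wB_{l+1})&=\Big(-2\ep kw'J_l+\ep^2\Big[\frac{2mw'}s-w''+\frac{b^2-4(l+1)b}{4s^2}\,w\Big]J_{l+1}\Big)e^{i(l+1)\theta},\\
 -h_{-A}(wB_l)&=\Big(-2\ep kw'J_{l+1}+\ep^2\Big[\frac{2mw'}s+w''-\frac{b^2+4lb}{4s^2}\,w\Big]J_l\Big)e^{il\theta}.
\end{align*}
The terms of order $\ep$ cancel, because $2kw'=-\tau_0fw$. The terms of order $\ep^2$ are those in the statement, with
\[
 R_1=-w''+\frac{b^2-2b}{4s^2}\,w+N,
\]
except that they are computed with $f_\ep,b_\ep,w_\ep$. Now $U_\ep\to U_0$ in $C_b^1$ and $U_\ep(0)=0$. Hence $f_\ep$, $f_\ep'$, $f_\ep/s$, $b_\ep/s$ and $b_\ep/s^2$ converge uniformly to bounded limits. So $R_0$ and $R_1$ converge in $L^2(0,\infty)$, and by \eqref{eq:norm} we may replace them by their limits.

On the support of $\Psi_1$ one has $|x|\geq c/\ep$. Because of the prefactor $\ep$, only two kinds of terms survive in $H\Psi_1$. They are the first term of \eqref{eq:Dz}, and the terms of $h_{\pm A}$ in which one radial derivative falls on $c_\pm$ and the other on the Bessel function. By \eqref{eq:bessel}, they give the second formula.
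\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Let $\lambda:=-m\Omega$. By \eqref{eq:Omega}, $R_0-\lambda w$ is orthogonal to $w$ in $L^2(0,\infty)$. Write $c_\pm=c_0\pm c_1$ and $\Psi=\Psi_0+\Psi_1$. Lemma \ref{lem:quasi} and \eqref{eq:norm} give
\begin{multline}\label{eq:final}
 \limsup_{\ep\to0}\frac{\|(H-\ep^2\lambda)\Psi\|_{L^2}}{\ep^2\|\Psi\|_{L^2}}\leq C\big\|R_0-\lambda w+2kc_0'-\tau_0fc_0\big\|_{L^2(0,\infty)}\\
 +C\big\|R_1+2kc_1'+\tau_0fc_1\big\|_{L^2(0,\infty)},
\end{multline}
with $C$ independent of $c_0,c_1\in C_c^\infty(0,\infty)$.

A function $z\in L^2(0,\infty)$ that is orthogonal to all the functions $2kc_0'-\tau_0fc_0$ solves $2kz'=-\tau_0fz$, so it is a multiple of $w$. A function orthogonal to all the functions $2kc_1'+\tau_0fc_1$ is a multiple of $1/w$, so it vanishes. The two families are therefore dense in $w^\perp$ and in $L^2(0,\infty)$ respectively, and the right-hand side of \eqref{eq:final} can be made arbitrarily small.

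It follows that the distance between $\ep^2\lambda$ and the spectrum of $H|_{\cH_m}$ is $o(\ep^2)$. By Lemma \ref{lem:ess}, for small $\ep$ the nearest point of this spectrum is an eigenvalue.
\end{proof}

\appendix

\section{Power series for $\cA_T$ and $\cJ_T$}

We prove Proposition \ref{prop:series}. The expansion over Matsubara frequencies is Gor'kov's \cite{G}. Its control through weighted $L^1$ norms of resolvent kernels follows \cite{FHL,DHM1}.

Let $\Sigma=\{z\in\C:|\im z|\leq\delta(\re z+\mu+1)\}$, with $\delta\in(0,1)$ so small that $\Sigma$ does not meet $\{i\omega:|\omega|\geq\pi T_c/2\}$. On the latter set and on $\partial\Sigma$ one has $\dist(z,[-\mu,\infty))\geq c(1+|z|)$. Hence $\varsigma:=\sqrt{-z-\mu}$ satisfies $\re\varsigma\geq c(1+|z|)^{1/2}$ there. The operator $(z-h_0)^{-1}$ is the convolution with
\[
 G_z(x)=-\frac{K_0(\varsigma|x|)}{2\pi}\quad(d=2),\qquad G_z(x)=-\frac{e^{-\varsigma|x|}}{4\pi|x|}\quad(d=3),
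\]
where $K_0$ is the modified Bessel function. Put $|\varphi|_a:=\|e^{2\kappa|x|}\varphi\|_{L^a}$. If $\kappa$ is small, then for all these $z$
\begin{equation}\label{eq:G}
 (1+|z|)\,|G_z|_1+(1+|z|)^{1/2}|\nabla G_z|_1+|G_z|_2+|V|_1+|V|_\infty\leq C.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:series}]
\emph{Step (i): the series.} For small $\|u\|$, \eqref{eq:G} gives the norm convergent expansion
\begin{equation}\label{eq:neumann}
 (z-h_A)^{-1}=G_z\sum_{j\geq0}\Big(-2A\cdot pG_z+\big(|A|^2+i\dive A\big)G_z\Big)^j.
\end{equation}
We have $\nu_T(\lambda)=\frac12+T\sum_\omega(i\omega-\lambda)^{-1}$, where $\omega\in\pi T(2\Z+1)$ and the symmetric partial sums converge boundedly. Hence
\begin{equation}\label{eq:mats}
 \nu_T(H(u))=\nu_T(H(A,0))+T\sum_\omega\sum_{j\geq1}\mathbf G_\omega(\boldsymbol\Delta\mathbf G_\omega)^j,
\end{equation}
where $\boldsymbol\Delta$ is the off-diagonal part of $H(u)$ and
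\[
 \mathbf G_\omega=\diag\big((i\omega-h_A)^{-1},\,-(-i\omega-h_{-A})^{-1}\big).
\]
The first term of \eqref{eq:mats} is diagonal, and its upper left entry is
\begin{equation}\label{eq:contour}
 \nu_T(h_A)=\frac1{\pi i}\int_{\partial\Sigma}\tilde\nu_T(z)\,(z-h_A)^{-3}\,dz.
\end{equation}
Here $\tilde\nu_T$ is the second primitive of $\nu_T$ that decays exponentially in $\Sigma$.

Insert \eqref{eq:neumann} into \eqref{eq:mats} and \eqref{eq:contour}, and multiply on the left by $p-A$ to get the current. For fixed $\omega$ or $z$ there are at most $C^N$ terms of degree $N$ in $u$. Each is a product of convolutions with $G_z$ or $\nabla G_z$, of multiplications by $A$ or $\dive A$, and of operators $\Delta$ or $\Delta^*$. We define $\cN_N$ by collecting these terms, letting the $N$ occurrences of $u$ be independent, and symmetrizing. The term of degree zero in the current vanishes by parity.

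\smallskip
\emph{Step (ii): the estimates.} The kernel of such a product at $(x,y)$ is an integral over polygonal paths $x=x_0,x_1,\dots,x_j=y$. Each step carries a factor $G_z$, $\nabla G_z$ or $V$. The configurations $u_i$ are evaluated at the projections of vertices or of midpoints of steps. If $\lambda$ is the length of the path, then $|r|\leq\lambda$ and all these points lie within distance $\lambda$ of $X$. So $e^{\kappa|r|}$ times the product of the $|u_i|$ is at most
\[
 e^{2\kappa\lambda}\prod_i\|u_i\|_{X,\kappa_i}.
\]
We distribute $e^{2\kappa\lambda}$ over the steps and use Young's inequality and \eqref{eq:G}.

A term of the double sum in \eqref{eq:mats} contains at least one factor $V$. We estimate it by $|V|_\infty$, and all other factors in $|\cdot|_1$. There are at least two resolvents, and the outer derivative $p$ falls on at most one of them. The result is bounded by $C^N|\omega|^{-3/2}$, which is summable.

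A term coming from \eqref{eq:contour} contains three resolvents, each beginning with $G_z$. We estimate the leading factors of the second and third by $|G_z|_2$, and all other factors in $|\cdot|_1$. The result is bounded by $C^N$, and $\tilde\nu_T$ is integrable on $\partial\Sigma$.

This proves \eqref{eq:multi} without derivatives in $T$. Since $\partial_TG_{i\omega}=-(i\omega/T)\,G_{i\omega}*G_{i\omega}$, the first two derivatives of $G_{i\omega}$ in $T$ obey the same $|\cdot|_1$ bounds as $G_{i\omega}$. The derivatives of $\tilde\nu_T$ decay exponentially. So \eqref{eq:multi} holds in general.

\smallskip
\emph{Step (iii): the remaining claims.} Apart from the factor $A(x)$ in the current, the points $x$ and $y$ enter only through the first and the last convolution. Translations are continuous in $L^1$ and $L^2$, so the kernels are uniformly continuous. Hence $\cN(u)$ is continuous in $X$, uniformly in $r$.

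With $\mathbf J=\big(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\big)$ one has $\mathbf JH(u)\mathbf J^{-1}=-\overline{H(u)}$. Since $\nu_T(-\lambda)=1-\nu_T(\lambda)$, the kernel $\cA_T(u)$ is symmetric. Together with the invariance under translations and reflections of $x_3$, this shows that $\cA_T(u)\in C_b(\R^2,E)$.

Finally,
\[
 \cA_1(u)=2T\sum_\omega G_{i\omega}\,(V\alpha)\,G_{-i\omega}.
\]
By \eqref{eq:G}, this is the convolution of $V\alpha$ with a kernel of the stated class. Its symbol is $2T\sum_\omega(i\omega-\xi_+)^{-1}(-i\omega-\xi_-)^{-1}$, which equals \eqref{eq:L}. The claim on $\cJ_1$ is the case $N=1$ of the path representation.
\end{proof}

\end{document}
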